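\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Hurwitz spaces of degree seven and eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hurwitz space of degree $7$ and genus $36$,
and that of degree $8$ and genus $21$, have positive geometric genus.
In particular, the corresponding gonality loci in the moduli of curves are not uniruled.
We also prove, by means of elliptic surfaces, that the Hurwitz space of degree $7$
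is uniruled in genus $14$, $15$, $16$, $17$, $19$, $20$, $21$ and $25$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

This article is concerned with the genera at which
the moduli spaces of curves of gonality $7$ and $8$ cease to be covered by rational curves.
We work over ${\C}$.
Let $H_{g,d}$ be the Hurwitz space of connected, simply branched covers $C\to{\proj}^1$
of degree $d$ and genus $g$, with unordered branch points,
considered up to the automorphisms of ${\proj}^1$.
It is an irreducible variety of dimension $2g+2d-5$.
When $d<(g+2)/2$, it is birational to the locus of $d$-gonal curves in $M_g$ (\cite{AC}).

Classically, $H_{g,d}$ is unirational for $d\leq5$.
In degree $7$ unirationality is known for $g\leq13$, the last case being due to Keneshlou and Tanturri \cite{KT}.
In degree $8$ the largest known case is $g=14$, due to Verra \cite{Ve}.
Schreyer and Tanturri (\cite{ST} \S 1) surveyed these results and asked how far the two ranges extend.
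Our first result gives an obstruction not far above them.

\begin{theorem}[\S \ref{sec: proof 1}]\label{thm: form}
Let $(g,d)=(36,7)$ or $(21,8)$.
Then every smooth projective model of $H_{g,d}$ carries a nonzero holomorphic canonical form.
\end{theorem}

Thus the $7$-gonal locus in $M_{36}$ and the $8$-gonal locus in $M_{21}$ are not uniruled.
By \cite{BS}, the group $CH_0(U)_{{\Q}}$ is infinite dimensional
for every dense Zariski open set $U$ of either of them.
For comparison, all Hurwitz spaces recorded in \cite{ST} as proven not to be unirational have $d\geq11$.
Farkas \cite{Fa1} found effective canonical divisors on some Hurwitz spaces dominating $M_g$,
and his bound \cite{Fa2} for uniruled subvarieties of $M_g$ applies when the gonality is close to $g/2$.
Ordering the branch points leads to a rather different problem, studied in \cite{FM}.

The form in Theorem \ref{thm: form} is constructed from its divisor.
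A representation of ${\Sym}_d$ attaches to each cover a vector bundle on ${\proj}^1$,
studied by Castryck, Vermeulen and Zhao \cite{CVZ}.
We use the standard representation and one of dimension $14$,
and our divisor is the locus where one of the two bundles is unbalanced.
The part coming from the standard representation is the Maroni divisor.
Its class was studied by van der Geer and Kouvidakis \cite{GK},
and Deopurkar and Patel \cite{DP} treated the syzygy bundles over a partial compactification.
Our calculation in \S \ref{sec: class} is a variant of theirs.

The proof uses very little about the boundary.
We calculate precisely only where two branch points collide.
Along the other boundary divisors we merely show that the pole order, a priori a rational number, is less than $1$.
A theorem of Mulazzani and Piergallini \cite{MP} on liftable braids then forces this order to be an integer.

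Our second result goes in the opposite direction.

\begin{theorem}[\S \ref{sec: proof 2}]\label{thm: uniruled}
The space $H_{g,7}$ is uniruled for $g=14,15,16,17,19,20,21,25$.
More precisely, let $n=4$ for $14\leq g\leq17$, $n=5$ for $19\leq g\leq21$, and $n=6$ for $g=25$.
Then a general cover $C\to{\proj}^1$ in $H_{g,7}$ is the restriction of
a genus one fibration $S\to{\proj}^1$ with $\chi({\Oh}_S)=n$
to a curve $C\subset S$ with $\dim|C|\geq g+12-6n$.
\end{theorem}

The use of moving curves on surfaces is a standard approach to uniruledness (see, e.g., \cite{Se}).
The point is to show that the curves obtained are general.
We do this by smoothing a comb of elliptic surfaces.
The teeth improve the positivity of a normal bundle, as in \cite{GHS},
and the handle is a constant elliptic fibration, as in the covers used in \cite{BP}.

It follows that the least $g$ for which $H_{g,7}$ is not uniruled
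is $18$, $22$, $23$, $24$, or between $26$ and $36$.
We do not decide which it is,
nor do we determine the Kodaira dimension of the two spaces in Theorem \ref{thm: form}.
No computer calculation is used.

Here is the plan of the paper.
In \S \ref{sec: prelim} we set up the compactification and the vector bundles.
In \S \ref{sec: splitting} we show that these bundles are balanced for a general cover,
and in \S \ref{sec: class} we estimate the class of the locus where they are not.
Theorem \ref{thm: form} is deduced in \S \ref{sec: proof 1}.
\S \ref{sec: elliptic} and \S \ref{sec: proof 2}, which do not depend on \S \ref{sec: prelim} -- \S \ref{sec: proof 1},
contain the proof of Theorem \ref{thm: uniruled}.

\section{Preliminaries}\label{sec: prelim}

In \S \ref{sec: prelim} -- \S \ref{sec: proof 1} we let $(g,d)=(36,7)$ or $(21,8)$ and write $G={\Sym}_d$.
The number $b=2g+2d-2$ of branch points is $84$ or $56$ respectively.

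\subsection{Compactification}\label{ssec: cpt}

Let $X$ be the normalization of ${\Mbar}_{0,b}/{\Sym}_b$ in the function field of $H_{g,d}$.
It is projective, and is the coarse space of a smooth Deligne--Mumford stack (\cite{ACV}).
So $X$ has quotient singularities.
In particular it is ${\Q}$-factorial,
and canonical forms on its regular locus extend holomorphically to any resolution (\cite{FP}).

Let $\partial=X-H_{g,d}$ be the reduced boundary divisor.
For $2\leq k\leq b/2$, the boundary divisor of ${\Mbar}_{0,b}$ where $k$ points come together
descends to a ${\Q}$-divisor on ${\Mbar}_{0,b}/{\Sym}_b$. Let $B_k$ be its pullback to $X$.
We define the class $\psi$ on $X$ from $\psi_1+\cdots+\psi_b$ in the same way.
A component $E$ of $\partial$ appears in exactly one $B_k$.
We write $k_E=k$ and denote by $\tau_E$ the coefficient of $E$ in $B_k$.
Over a disc with coordinate $\varepsilon$ transversal to $E$ at a general point,
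$k_E$ of the branch points have mutual distances of order $|\varepsilon|^{\tau_E}$.
If $k_E\geq3$, then $\tau_E$ is an integer.

The maps ${\Mbar}_{0,b}\to{\Mbar}_{0,b}/{\Sym}_b\leftarrow X$ are unramified in codimension $1$ outside the boundary.
Hence the standard formulae on ${\Mbar}_{0,b}$ (see, e.g., \cite{FM} \S 1) give
\begin{equation}\label{eqn: K}
K_X+\partial\equiv\psi-\sum_kB_k, \qquad
\psi\equiv\sum_k\frac{k(b-k)}{b-1}B_k,
\end{equation}
where $\equiv$ is numerical equivalence.

Suppose $k_E=2$.
Let $(\sigma_1,\dots,\sigma_b)$ be the monodromy of a cover near $E$,
with $\sigma_1,\sigma_2$ belonging to the colliding points.
The half-twist of these points acts by $(\sigma_1,\sigma_2)\mapsto(\sigma_1\sigma_2\sigma_1^{-1},\sigma_1)$.
The orbit has length $1$, $2$ or $3$ according as $\sigma_1,\sigma_2$ are equal, disjoint, or have one letter in common.
In the last two cases the group $\langle\sigma_3,\dots,\sigma_b\rangle$
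is generated by transpositions and contains $\sigma_1\sigma_2$, so it contains $\sigma_1,\sigma_2$ and equals $G$.
Thus the orbit keeps its length modulo simultaneous conjugation, and
\begin{equation*}
\tau_E=1/2, \quad 1, \quad 3/2
\end{equation*}
in the respective cases.
Over a transversal disc the branch curve has local equation $z^2=\varepsilon^{2\tau_E}$,
so it is smooth, nodal or cuspidal.
The monodromy around the fiber $\varepsilon=0$ commutes with all $\sigma_i$ and hence is trivial.

\subsection{Liftable braids}

A braid on $b$ strands is \textit{liftable} for a simply branched cover of the disc
if it fixes the monodromy $(\sigma_1,\dots,\sigma_b)$.

\begin{theorem}[\cite{MP}, see also \cite{WW}]\label{thm: MP}
The group of liftable braids is generated by the liftable powers of half-twists along arcs joining two branch points.
\end{theorem}

We will use this in the following form.

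\begin{proposition}\label{prop: integrality}
Let $D$ be a numerically trivial ${\Q}$-divisor on $X$
whose coefficients are integers, except possibly along boundary divisors with $k_E\geq3$.
Then $D$ is the divisor of a rational function. In particular, all its coefficients are integers.
\end{proposition}

\begin{proof}
Let $X'\to X$ be a finite cover, with $X'$ normal and irreducible,
whose branch divisors are among the $E$ with $k_E\geq3$.
We first show that $X'=X$.

Let $\tilde{H}$ be the space of our covers of ${\proj}^1={\C}\cup\{\infty\}$ that are unramified over $\infty$,
equipped with an ordering of the fiber over $\infty$.
The general fiber of $\tilde{H}\to H_{g,d}$ is a bundle, with fiber the affine group,
over an open set of the Galois closure of the cover. Hence it is irreducible.
So $\tilde{H}$ is a connected covering space of the space of $b$ unordered points in ${\C}$,
and $\pi_1(\tilde{H})$ is the group of liftable braids.

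Since $\tilde{H}\to H_{g,d}$ is equidimensional,
the normalized pullback of $X'$ to $\tilde{H}$ is unramified in codimension $1$, and hence etale.
A liftable power of a half-twist is freely homotopic to a loop
along which two nearby branch points turn around each other while the others stay fixed in general position.
The image of this loop lies in a small disc in $X$ centered at a general point of a divisor with $k_E=2$,
and $X'$ is etale over this disc.
By Theorem \ref{thm: MP} the pullback is a trivial cover, so ${\C}(X')$ embeds in ${\C}(\tilde{H})$ over ${\C}(X)$.
As ${\C}(X)$ is algebraically closed in ${\C}(\tilde{H})$, we get $X'=X$.

In particular the abelian variety ${\rm Pic}^0(X)$ has no torsion, so it vanishes.
Therefore $mD={\rm div}(f)$ for some $m>0$ and some rational function $f$.
The cover obtained by adjoining an $m$-th root of $f$ is unramified
along every prime divisor where $D$ has integral coefficient.
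So it is trivial, and $f$ is an $m$-th power.
\end{proof}

\subsection{Resolvent bundles}\label{ssec: resolvent}

Let $V$ be a representation of $G$ of dimension $r$.
We denote by $a$ the dimension of the $(-1)$-eigenspace of $(12)$,
by $c$ the dimension of its subspace fixed by $(34)$,
and by $m$ the multiplicity of the eigenvalue $e^{2\pi i/3}$ of $(123)$.
We put
\begin{equation*}
s=\frac{ab}{2r}, \qquad h=\frac{a(r-a)}{8r}.
\end{equation*}
For a cover with Galois closure $p\colon\tilde{C}\to{\proj}^1$, let ${\V}=(p_{\ast}{\Oh}_{\tilde{C}}\otimes V)^G$.
Near a branch point $z=0$ with monodromy $\sigma$,
it is generated by the sections $v^+$ and $z^{1/2}v^-$, where $\sigma v^{\pm}=\pm v^{\pm}$.
So ${\V}$ has rank $r$ and degree $-rs$.

Consider the graded $G$-algebra
\begin{equation*}
A={\C}[y_1,\dots,y_d]/(y_1^2,\dots,y_d^2,\;y_1+\cdots+y_d).
\end{equation*}
For $1\leq j\leq d/2$, its piece $A_j$ is the irreducible representation for the partition $(d-j,j)$.
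Its character is the permutation character on $j$-element subsets minus that on $(j-1)$-element subsets.
We use $V_1=A_1$ and $V_2=A_{d-4}$.
Counting subsets gives the following values.
\begin{equation}\label{eqn: table}
\begin{array}{cc|cccccc}
d & V & r & a & c & m & s & h \\ \hline
7 & V_1 & 6 & 1 & 1 & 1 & 7 & 5/48 \\
7 & V_2 & 14 & 5 & 3 & 5 & 15 & 45/112 \\
8 & V_1 & 7 & 1 & 1 & 1 & 4 & 3/28 \\
8 & V_2 & 14 & 5 & 3 & 5 & 10 & 45/112
\end{array}
\end{equation}

\section{Generic splitting}\label{sec: splitting}

In this section we prove the following. The case of $V_1$ is due to Ballico \cite{Ba}.

\begin{proposition}\label{prop: balanced}
For $V=V_1,V_2$ and a general cover in $H_{g,d}$, we have ${\V}\simeq{\Oh}(-s)^{\oplus r}$.
\end{proposition}

\subsection{Reduction to linear algebra}

Let $\Sigma$ be a graph on the $d$ letters, possibly with multiple edges.
Each edge $e$ defines a transposition $\sigma_e$.
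For distinct points $p_e\in{\C}$ we have the ${\C}[z]$-submodule
\begin{equation}\label{eqn: module}
\{\,v\in V[z]\;|\;\sigma_ev(p_e)=v(p_e)\ \textrm{for all}\ e\,\}
\end{equation}
of $V[z]$. Its codimension is $a$ times the number of edges.
Let $\mathcal{Q}(\Sigma)$ be the closure of the set of these submodules in the Quot scheme of the affine line.

\begin{lemma}\label{lem: reduction}
Suppose that $\Sigma$ is connected with $b/2$ edges,
and that some $M\in\mathcal{Q}(\Sigma)$ contains no nonzero polynomial of degree $<s$.
Then Proposition \ref{prop: balanced} holds for $V$.
\end{lemma}

\begin{proof}
The condition on $M$ is open, so we may assume that $M$ is of the form \eqref{eqn: module}.
Consider the covers branched at $p_e\pm\sqrt{\varepsilon}$, with monodromy $\sigma_e$ at both points.
For small $\varepsilon\ne0$ they belong to $H_{g,d}$.
Their bundles ${\V}$ extend over $\varepsilon=0$,
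with local frames $v^+$ and $((z-p_e)^2-\varepsilon)^{1/2}v^-$.
The limit is the subsheaf of $V\otimes{\Oh}_{{\proj}^1}$ defined by the conditions in \eqref{eqn: module}.
By semicontinuity $H^0({\V}(s-1))=0$ for a general cover. Since $\deg{\V}=-rs$, the claim follows.
\end{proof}

The sets $\mathcal{Q}(\Sigma)$ are invariant under affine changes of $z$.
If $M\in\mathcal{Q}(\Sigma)$ and $M'\in\mathcal{Q}(\Sigma')$ have quotients with disjoint supports,
then $M\cap M'\in\mathcal{Q}(\Sigma+\Sigma')$, where $\Sigma+\Sigma'$ has the edges of both graphs.
Let $U_i(M)\subset V$ be the space of coefficients of $z^i$ in the elements of $M$ of degree $\leq i$.
The limit of $\{v(z/t)\,|\,v\in M\}$ as $t\to0$ is
\begin{equation*}
{\rm in}(M)=\bigoplus_{i\geq0}z^iU_i(M).
\end{equation*}
Thus ${\rm in}(M)\in\mathcal{Q}(\Sigma)$, and $\sum_i{\rm codim}\,U_i(M)={\rm codim}\,M$.

This already settles $V=V_1$.
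If $\Sigma$ is a spanning tree, the module \eqref{eqn: module} has codimension $r$ and $U_0=V^G=0$.
Hence $zV[z]\in\mathcal{Q}(\Sigma)$.
We intersect $s$ translates of it and apply Lemma \ref{lem: reduction}.

\subsection{Two heptagons}\label{ssec: heptagon}

Let $d=7$ and $V=A_3$. We take ${\Z}/7$ as the set of letters and write $[ijk]=y_iy_jy_k$.
There are five translation orbits of triples, represented by the triples with sum zero
\begin{equation*}
P_i=\{-i,0,i\}\quad(i=1,2,4), \qquad Q=\{1,2,4\}, \qquad Q'=\{3,5,6\}.
\end{equation*}
Let $U',U''\subset V$ be the spans of the translates of $P_1$ and of $P_2$ respectively,
and let $\ell$ be the sum of the translates of $P_1$.
Every pair of letters lies in exactly one translate of $Q$ and one of $Q'$.
So there is a linear form $\varphi$ on $V$ with value $-1$ on the triples $\{j,j+1,j+3\}$,
value $1$ on the triples $\{j,j+2,j+3\}$, and value $0$ on the others.

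\begin{lemma}\label{lem: Fourier}
We have $\dim U'=\dim U''=7$, $U'\cap U''={\C}\ell$ and $U'+U''={\rm Ker}\,\varphi$.
\end{lemma}

\begin{proof}
For $\eta^7=1$, let $V_\eta$ be the largest quotient of $V$ on which translation by $1$ acts by $\eta^3$.
In $V_\eta$, a triple with sum $j$ equals $\eta^j$ times the representative of its orbit.
The relations $y_iy_{-i}\sum_jy_j=0$ for $i=1,2,4$ become
\begin{align*}
P_1+(\eta^3+\eta^{-3})P_2+\eta^{-2}Q+\eta^{2}Q'&=0,\\
P_2+(\eta+\eta^{-1})P_4+\eta^{-4}Q+\eta^{4}Q'&=0,\\
P_4+(\eta^2+\eta^{-2})P_1+\eta^{-1}Q+\eta Q'&=0.
\end{align*}
Let $\eta\ne1$ and work modulo $P_1,P_2$.
The first relation gives $Q=-\eta^2x$ and $Q'=\eta^{-2}x$ for some $x$, and the third gives $P_4=(\eta-\eta^{-1})x$.
The second then reads $2(\eta^2-\eta^{-2})x=0$.
Hence $V_\eta$ is spanned by $P_1,P_2$.
For $\eta=1$ we get $P_1=P_2=P_4$ and $Q+Q'=-3P_1$, so this quotient is spanned by $P_1,Q$.
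Since $\dim V=14$, all these spanning pairs are bases.
So $U'$ and $U''$ have dimension $7$ and meet in the translation-invariant line ${\C}\ell$.
Their sum is a hyperplane on which $\varphi$ vanishes.
\end{proof}

Let $\Sigma'$ be the heptagon with edges $\{j,j+1\}$, and $\Sigma''$ the one with edges $\{j,j+2\}$.

\begin{lemma}\label{lem: block}
The set $\mathcal{Q}(\Sigma'+\Sigma'')$ contains
\begin{equation*}
M_0=z^4{\C}\ell\oplus z^5{\rm Ker}\,\varphi\oplus z^6V[z].
\end{equation*}
\end{lemma}

\begin{proof}
Let $M$ be the module \eqref{eqn: module} for $\Sigma'$, with the point $p_j$ assigned to $\{j,j+1\}$.
It contains $(z-p_{j-2})(z-p_{j+1})y_{j-1}y_jy_{j+1}$. Hence $U_2(M)\supset U'$.

Given any three letters, choose numbers $\lambda_j$, nonzero exactly for these letters,
with $\sum_j\lambda_j(p_j-p_{j-1})=0$.
We can then solve $\mu_{j+1}-\mu_j=(\lambda_j-\lambda_{j+1})p_j$ for $j\in{\Z}/7$.
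The value of $x(z)=\sum_j(\lambda_jz+\mu_j)y_j$ at $p_j$ is fixed by $(j,j+1)$, so $x^3\in M$.
The coefficient of $z^3$ in $x^3$ is a nonzero multiple of the given triple. Hence $U_3(M)=V$.

Since ${\rm codim}\,M=35=14+14+7$, we must have ${\rm in}(M)=z^2U'\oplus z^3V[z]$.
The same holds for $\Sigma''$ and $U''$.
Translating these two modules to $z=\pm1$ and intersecting them, we find in $\mathcal{Q}(\Sigma'+\Sigma'')$ the module
\begin{equation*}
(z^2-1)^2\,\{\,v\in V[z]\;|\;v(1)\in U',\ v(-1)\in U''\,\}.
\end{equation*}
It has $U_3=0$, $U_4=U'\cap U''$, $U_5=U'+U''$ and $U_6=V$. Now we apply Lemma \ref{lem: Fourier}.
\end{proof}

\subsection{Proof of Proposition \ref{prop: balanced}}

It remains to treat $V=V_2$.
When $d=8$, we take $({\Z}/7)\cup\{\infty\}$ as the set of letters.
Taking the fourth power of $\sum_{j\in I}y_j=-\sum_{j\notin I}y_j$ for $|I|=4$,
we see that complementary monomials are equal in $A_4$.
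So multiplication by $y_\infty$ is an ${\Sym}_7$-equivariant surjection, hence an isomorphism,
from the space of \S \ref{ssec: heptagon} to $A_4$.
In this way Lemma \ref{lem: block} applies in both degrees.

For $d=7$ we put $q=3$ and let $\gamma$ be the $3$-cycle $0\mapsto1\mapsto2\mapsto0$. Then
\begin{align*}
\gamma\ell&=[012]+[023]+[034]+[345]+[456]+[156]+[126],\\
\gamma^{-1}\ell&=[012]+[013]+[134]+[345]+[456]+[256]+[026].
\end{align*}
For $d=8$ we put $q=2$ and let $\gamma$ be the $3$-cycle $0\mapsto1\mapsto\infty\mapsto0$. Then
\begin{align*}
\gamma\ell&=[012]+[023]+[156]+[126]+[123]+[234]+[016],\\
\gamma^{-1}\ell&=[012]+[456]+[056]+[026]+[023]+[156]+[016].
\end{align*}
Among these triples, $\varphi$ is $1$ on $[023],[126],[134]$, is $-1$ on $[156],[013],[026]$, and is $0$ on the rest.
So in both cases
\begin{equation}\label{eqn: values}
\varphi(\gamma\ell)=1, \qquad \varphi(\gamma^{-1}\ell)=-1.
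\end{equation}

The graph $\Sigma=\sum_{i=1}^q\gamma^{i}(\Sigma'+\Sigma'')$ is connected and has $14q=b/2$ edges.
Choose distinct $z_1,\dots,z_q\in{\C}$.
Let $M\in\mathcal{Q}(\Sigma)$ be the intersection of the translates of $\gamma^iM_0$ to $z_i$,
and let $v\in M$ have degree $<s=5q$.
With $p(z)=\prod_i(z-z_i)$, the polynomial $v/p^4$ has degree $<q$ and its value at $z_j$ is in ${\C}\gamma^j\ell$.
Hence
\begin{equation*}
v=p(z)^5\sum_j\frac{c_j\,\gamma^j\ell}{z-z_j}
\end{equation*}
for some $c_j\in{\C}$.
Since $\varphi(\gamma^{-i}v)$ is divisible by $(z-z_i)^6$ and $\varphi(\ell)=0$, we have
\begin{equation*}
\sum_{j\ne i}\frac{\varphi(\gamma^{j-i}\ell)}{z_i-z_j}\,c_j=0 \qquad (1\leq i\leq q).
\end{equation*}
The determinant of this system is
\begin{equation*}
\frac{\varphi(\gamma\ell)^3-\varphi(\gamma^{-1}\ell)^3}{(z_1-z_2)(z_2-z_3)(z_3-z_1)}\quad(q=3), \qquad
\frac{\varphi(\gamma\ell)\,\varphi(\gamma^{-1}\ell)}{(z_1-z_2)^2}\quad(q=2).
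\end{equation*}
It is nonzero by \eqref{eqn: values}. So $v=0$, and Lemma \ref{lem: reduction} applies.
\qed

\section{The class of the jumping divisor}\label{sec: class}

Let $V=V_1$ or $V_2$. We have $\chi({\V}(s-1))=0$.
Locally in a family of covers, the cohomology of ${\V}(s-1)$ is therefore computed by a square matrix.
By Proposition \ref{prop: balanced} its determinant defines an effective divisor on $H_{g,d}$.
Let $\Theta_V$ be its closure in $X$. In this section we estimate the class of $\Theta_V$.

\begin{proposition}\label{prop: class}
There are rational numbers $w_E$, indexed by the components of $\partial$, such that
$h\psi\equiv\Theta_V+\sum_Ew_EE$ and the following holds.

(1) If $k_E=2$, then $w_E\in4h\tau_E-e_E+{\Z}_{\geq0}$,
where $e_E=0$, $c/4$, $m/3$ for $\tau_E=1/2$, $1$, $3/2$ respectively.

(2) If $k_E\geq3$, then $w_E\geq0$.
\end{proposition}

We use the residue formula for Chern classes (\cite{Oh}, \cite{EV} Appendix B).
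Let $\mathcal{E}$ be a vector bundle on a smooth projective surface,
with a flat connection having logarithmic poles along a normal crossing divisor $\sum D_i$.
Let $R_i$ be the residue along $D_i$, so that a frame $z^{\rho}v$ with $v$ flat has residue $\rho$.
Let $\nu_i$ be the degree of the normal bundle of the immersed normalization of $D_i$. Then
\begin{equation}\label{eqn: residue}
\begin{split}
c_1(\mathcal{E})&\equiv-\sum_i{\rm tr}(R_i)D_i,\\
2\,{\rm ch}_2(\mathcal{E})&=\sum_i{\rm tr}(R_i^2)\nu_i+2\sum_x{\rm tr}(R_xR_x'),
\end{split}
\end{equation}
where $x$ runs over the crossings and $R_x,R_x'$ are the residues along the two branches at $x$.

\subsection{Test surfaces}\label{ssec: test}

We fix a positive integer $N$ divisible by $2r|G|$.
Take a general complete intersection curve in $X$.
Let $\Gamma$ be a finite cover of it which has ramification index $N$ at all points over the divisors with $k_E\geq3$,
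and is unramified over the divisors with $k_E=2$.
For $t\in\Gamma$ lying over $E$, we put $k_t=k_E$, and $\tau_t=N\tau_E$ or $\tau_E$ in these two cases.

The targets of our covers fit into a ${\proj}^1$-bundle $Y_0\to\Gamma$ with branch curve ${\B}\subset Y_0$.
Over a boundary point $t$ we take the model in which $k_t$ branches of ${\B}$ meet and the others stay apart.
The class $\psi$ is minus the self-intersection of the branch curve after its branches are separated.
Therefore
\begin{equation}\label{eqn: psi}
\psi\cdot\Gamma=-{\B}^2+\sum_tk_t^2\tau_t.
\end{equation}
The Galois closures form a $G$-cover of $Y_0-{\B}$.
Indeed, there is no monodromy around the fibers over the boundary points, by \S \ref{ssec: cpt} and by our choice of $N$.
So $V$ defines a flat bundle on $Y_0-{\B}$.

Let $Y\to Y_0$ be the minimal sequence of blow-ups after which the total transform of ${\B}$ has normal crossings.
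We extend the flat bundle to a bundle $\mathcal{E}$ on $Y$ with logarithmic connection.
Along the proper transform ${\B}'$ of ${\B}$ we take the residue with eigenvalues $\alpha_1,\dots,\alpha_r\in\{0,1/2\}$.
Their mean is $\bar{\alpha}=a/2r$, and $\sum_l(\alpha_l-\bar{\alpha})^2=2h$.
The residues along the exceptional curves will be chosen in \S \ref{ssec: local}.
They will be scalar along every exceptional curve meeting ${\B}'$.

Let $\mathcal{W}$ be the twist of $\mathcal{E}$ by a line bundle $M$ on $Y_0$ of fiber degree $s-1$.
Its direct image on $\Gamma$ vanishes, and its first direct image has finite length.
If $l_t$ is the length at the boundary point $t$, we have
\begin{equation}\label{eqn: Leray}
-\chi(\mathcal{W})=\Theta_V\cdot\Gamma+\sum_tl_t.
\end{equation}

Let $f_j$ be the total transforms in $Y$ of the exceptional curves of the successive blow-ups.
They are mutually orthogonal, $f_j^2=-1$, and $K_Y=K_{Y_0}+\sum f_j$.
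We number the eigenvalues of all residues by $l=1,\dots,r$,
compatibly with simultaneous diagonalization where two exceptional curves cross.
Using the $l$-th eigenvalues as coefficients, we obtain a ${\Q}$-divisor, which we write as
\begin{equation*}
Z_l=\alpha_l{\B}+\sum_jx_{lj}f_j.
\end{equation*}
Here ${\B}$ denotes the total transform.
By \eqref{eqn: residue}, the Chern character of $\mathcal{E}$ is $\sum_le^{-Z_l}$, except for a correction at the nodes of ${\B}'$.
At such a node ${\rm tr}(R_xR_x')$ is $(a-c)/4$ instead of $a/4$, which lowers ${\rm ch}_2$ by $c/4$.

On $Y_0$ we have $\chi({\Oh}_{Y_0})=K_{Y_0}^2/8$.
The class $\xi=M-\bar{\alpha}{\B}-K_{Y_0}/2$ has fiber degree $0$, so $\xi^2=0$.
The Riemann--Roch polynomial of $Y$, summed over the classes $M-Z_l$, is therefore
\begin{equation*}
\frac12\sum_l\bigl(\xi-(\alpha_l-\bar{\alpha}){\B}\bigr)^2-\frac12\sum_{l,j}x_{lj}(x_{lj}+1)
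=h{\B}^2-\frac12\sum_{l,j}x_{lj}(x_{lj}+1).
\end{equation*}
Thus $\chi(\mathcal{W})=h{\B}^2-\sum_te_t$. Here $e_t=c/4$ if $(k_t,\tau_t)=(2,1)$, and otherwise
\begin{equation*}
e_t=\frac12\sum_l\sum_{f_j\,{\rm over}\,t}x_{lj}(x_{lj}+1).
\end{equation*}
Together with \eqref{eqn: psi} and \eqref{eqn: Leray}, this gives
\begin{equation}\label{eqn: degree}
h\psi\cdot\Gamma=\Theta_V\cdot\Gamma+\sum_t(l_t+hk_t^2\tau_t-e_t).
\end{equation}

\subsection{Local terms}\label{ssec: local}

If $(k_t,\tau_t)=(2,1/2)$, there is no blow-up and $e_t=0$.

If $(k_t,\tau_t)=(2,3/2)$, the cusp is resolved by three blow-ups, and ${\B}={\B}'+2f_1+f_2+f_3$.
The monodromies around the three exceptional curves are a $3$-cycle, a transposition and the identity.
The third curve meets the other two and ${\B}'$, and there are no other crossings.
We choose the eigenvalues $\rho_1,\rho_2,\rho_3$ of the residues in $[0,1)$, so that $\rho_3=0$. Then
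\begin{equation*}
(x_1,x_2,x_3)=(\rho_1-2\alpha,\;\rho_2-\rho_1-\alpha,\;-\rho_1-\rho_2-\alpha).
\end{equation*}
The eigenvalues can be grouped as follows.
\begin{equation*}
\begin{array}{c|c|c|c}
(\alpha,\rho_1,\rho_2) & \textrm{multiplicity} & (x_1,x_2,x_3) & \frac12\sum x_j(x_j+1) \\ \hline
(0,\,0,\,0) & r-a-m & (0,\,0,\,0) & 0 \\
(1/2,\,0,\,1/2) & a-m & (-1,\,0,\,-1) & 0 \\
(0,\,1/3,\,0) & m & (1/3,\,-1/3,\,-1/3) & 0 \\
(1/2,\,2/3,\,1/2) & m & (-1/3,\,-2/3,\,-5/3) & 1/3
\end{array}
\end{equation*}
Hence $e_t=m/3$.

\begin{lemma}\label{lem: deep}
If $k_t\geq3$, the residues can be chosen so that $e_t\leq hk_t^2\tau_t$.
\end{lemma}

\begin{proof}
We write $k=k_t$ and $\tau=\tau_t$.
In local coordinates the colliding branches are $z=\varepsilon^{\tau}z_i(\varepsilon)$, with the $z_i(0)$ distinct.
They are separated by $\tau$ blow-ups, which produce a chain $C_1,\dots,C_\tau$.
We have $f_j=C_j+\cdots+C_\tau$ and ${\B}={\B}'+k\sum f_j$, and only $C_\tau$ meets ${\B}'$.
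Let $\sigma$ be the monodromy around all $k$ branches.
The monodromy around $C_j$ is $\sigma^j$, which is trivial for $j=\tau$.
Near $C_1\cup\dots\cup C_{\tau-1}$ the flat bundle is a sum of eigenlines of $\sigma$.
On the $l$-th eigenline the residue $\rho_{lj}$ along $C_j$ can be chosen freely
subject to $\rho_{lj}\equiv j\beta_l$ mod ${\Z}$, where $\beta_l\in|G|^{-1}{\Z}$ is determined by the eigenvalue.

We put $\rho_{l0}=0$ and $u_{lj}=\rho_{lj}-\rho_{l,j-1}-k\bar{\alpha}+1/2$.
The fractional part $\theta_l$ of $u_{lj}$ is prescribed, it does not depend on $j$, and $\tau\theta_l\in{\Z}$.
We choose $u_{lj}=\theta_l-1$ for $j\leq\tau\theta_l$ and $u_{lj}=\theta_l$ for the other $j$. Then
\begin{equation*}
\sum_ju_{lj}=0, \qquad \sum_ju_{lj}^2=\tau\theta_l(1-\theta_l)\leq\tau/4.
\end{equation*}
In particular $\rho_{l\tau}=\tau(k\bar{\alpha}-1/2)$ is an integer independent of $l$, as required.
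Since $x_{lj}+1/2=u_{lj}-k(\alpha_l-\bar{\alpha})$, we obtain
\begin{equation*}
e_t=hk^2\tau+\frac12\sum_{l,j}\Bigl(u_{lj}^2-\frac14\Bigr)\leq hk^2\tau. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[(Proof of Proposition \ref{prop: class})]
The construction of $Y$ and $\mathcal{W}$ can be carried out over a whole neighborhood in $X$ of a general point of $E$,
after extracting an $N$-th root of the equation of $E$ when $k_E\geq3$.
Since our curve is general, $l_t$ is the vanishing order over $E$
of the determinant of a square matrix computing the cohomology of $\mathcal{W}$.
So $l_t+hk_t^2\tau_t-e_t$ depends only on $E$.
We define $w_E$ as this number, divided by $N$ when $k_E\geq3$.
Then (1) and (2) follow from the above values of $e_t$.
By \eqref{eqn: degree}, the class $h\psi-\Theta_V-\sum w_EE$ has degree $0$
on general complete intersections of arbitrary very ample divisors.
By the Hodge index theorem it is numerically trivial.
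\end{proof}

\section{Proof of Theorem \ref{thm: form}}\label{sec: proof 1}

We add the relations of Proposition \ref{prop: class} for $V_1$ and $V_2$.
In this section $h$, $c$, $m$, $e_E$, $w_E$ and $\Theta$ stand for the sums over the two representations.
From \eqref{eqn: table} we read off that $h=85/168$ for $d=7$ and $h=57/112$ for $d=8$. So in both cases
\begin{equation*}
h=\frac{b+1}{2b}, \qquad c=4, \qquad m=6.
\end{equation*}
It is the first equality that singles out our two genera.
Since $(1-h)/(b-1)=1/2b$, the formulae \eqref{eqn: K} give
\begin{equation*}
K_X+\partial\equiv\Theta+\sum_Ea_EE, \qquad
a_E=w_E+\tau_E\Bigl(\frac{k_E(b-k_E)}{2b}-1\Bigr).
\end{equation*}

If $k_E\geq3$, then $k_E(b-k_E)\geq3(b-3)>2b$, and so $a_E>0$.
If $k_E=2$, then $a_E$ exceeds
\begin{equation*}
4h\tau_E-e_E-\frac{2\tau_E}{b}=2\tau_E-e_E
\end{equation*}
by a nonnegative integer.
For $\tau_E=1/2$, $1$, $3/2$ we have $e_E=0$, $1$, $2$, so $2\tau_E-e_E=1$ in all three cases.
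Hence $a_E$ is a positive integer when $k_E=2$.

We can now apply Proposition \ref{prop: integrality} to $K_X+\partial-\Theta-\sum a_EE$.
It tells us that every $a_E$ is an integer, hence at least $1$, and that
\begin{equation*}
K_X\sim\Theta+\sum_E(a_E-1)E.
\end{equation*}
The right side is effective.
So there is a nonzero holomorphic canonical form on the regular locus of $X$.
By \S \ref{ssec: cpt} it extends to a resolution of $X$.
\qed

\section{Elliptic surfaces with a $7$-section}\label{sec: elliptic}

In this section we prepare a criterion for the uniruledness of $H_{g,7}$,
and the rational surfaces from which our examples will be assembled.

\subsection{A criterion}\label{ssec: criterion}

Let $\mathcal{G}$ be the stack of pairs $(F,D)$,
where $F$ is an integral curve of arithmetic genus $1$ with at most a node,
and $D$ is an effective divisor of degree $7$ on its smooth locus.
A map $B\to\mathcal{G}$ is a family $\pi\colon S\to B$ with a divisor $C\subset S$.
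We attach to it the line bundle $\lambda=\pi_{\ast}\omega_{S/B}$ and the rank $7$ bundles
\begin{equation*}
W=\pi_{\ast}{\Oh}_S(C), \qquad
{\N}=\pi_{\ast}(\Omega_{S/B}\otimes\omega_{S/B}(C)), \qquad
T={\N}^{\vee}.
\end{equation*}
They commute with base change, and they depend on $C$ only through ${\Oh}_S(C)$.
By duality the fiber of $T$ is ${\rm Ext}^1(\Omega_F,{\Oh}_F(-D))$.

The stack $\mathcal{G}$ is open in a ${\proj}^6$-bundle over the stack of curves $F$ with a point of ${\rm Pic}^7(F)$.
Locally such a point is $[7o]$ for a smooth point $o$, unique up to the etale group of $7$-torsion points.
So the latter stack is etale over $\overline{\mathcal{M}}_{1,1}$, whose tangent bundle is $\lambda^{\otimes10}$.
Hence $\mathcal{G}$ is a smooth Deligne--Mumford stack, and we have an exact sequence
\begin{equation}\label{eqn: tangent}
0\to W/{\Oh}_B\to T_{\mathcal{G}}|_B\to\lambda^{\otimes10}\to0.
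\end{equation}

\begin{proposition}\label{prop: criterion}
Suppose there is a family $(S,C)$ over ${\proj}^1$ with smooth general fiber
such that $C$ is smooth and connected of genus $g$, $\deg\lambda=n\geq2$, and $H^1(T)=0$.
Then a general cover in $H_{g,7}$ lies in such a family, and $\dim|C|\geq g+12-6n$.
If $g\geq6n-11$, then $H_{g,7}$ is uniruled.
\end{proposition}

\begin{proof}
Consider the problem of lifting $S\supset C$ along a small extension of Artin rings, a lift of $C\to{\proj}^1$ being given.
Over an affine open set of ${\proj}^1$, the family of nodal curves $S$ can be lifted.
So can the embedding of $C$, because $\pi$ is smooth along $C$.
These local lifts have no infinitesimal automorphisms and form a torsor under $T$.
Since $H^1(T)=0$, a global lift exists.
So $S$ extends over the formal universal deformation of $C\to{\proj}^1$,
and this extension is algebraizable because $C$ is relatively ample.
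Hence the geometric generic cover in $H_{g,7}$, and with it a general one, lies in such a family.

The surface $S$ has at most rational double points, $\chi({\Oh}_S)=n$, and $\omega_S=\pi^{\ast}{\Oh}(n-2)$.
Since $H^2({\Oh}_S(C))=0$, Riemann--Roch and adjunction give
\begin{equation*}
h^0({\Oh}_S(C))\geq n+g-1-7(n-2)=g+13-6n.
\end{equation*}
If this is at least $2$, a pencil through $C$ defines a rational map ${\proj}^1\dashrightarrow H_{g,7}$.
Suppose that this map is constant.
A general cover has no automorphisms, so the pencil is then generically trivial and $S$ is birational to $C\times{\proj}^1$.
This contradicts $p_g(S)=n-1>0$.
\end{proof}

\subsection{Rational elliptic surfaces}\label{ssec: rational}

Let $\langle P,Q\rangle$ be a general pencil of plane cubics, with base points $b_1,\dots,b_9$.
Let $\pi\colon S\to{\proj}^1$ be the associated elliptic surface, $H$ the class of a line,
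$e_i$ the exceptional curves, and $F$ the fiber class.
For $u=1,2,3$ we put
\begin{equation*}
\Lambda_1=2H-e_8-e_9, \qquad \Lambda_2=H, \qquad \Lambda_3=H-e_9,
\end{equation*}
\begin{equation*}
{\LL}_u=\Lambda_u+e_1+\cdots+e_{u+2}.
\end{equation*}
The system $|\Lambda_u|$ is free, and its general member is a smooth rational curve with $\Lambda_u\cdot F=5-u$.
Adding $e_1,\dots,e_{u+2}$, we get a smooth disconnected curve $C\in|{\LL}_u|$ which avoids the nodes of the fibers.
It has degree $7$ over ${\proj}^1$, with ramification divisor of degree $8-2u$.
We have $h^0({\LL}_u)=5-u$ and $h^1({\LL}_u)=0$.
Restriction to a fiber identifies $H^0({\LL}_u)$ with $H^0({\LL}_u|_F-b_1-\cdots-b_{u+2})$.

\begin{lemma}\label{lem: tooth}
For this family we have $T\simeq{\Oh}(1)^{\oplus u}\oplus{\Oh}^{\oplus7-u}$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of the $12$ nodes of the fibers.
We have $\omega_{S/{\proj}^1}={\Oh}(F)$ and $\Omega_{S/{\proj}^1}=I(F)$.
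So ${\N}=\pi_{\ast}I({\LL}_u+2F)$, and $\chi({\N})=(5-u)+14-12=7-u$.
It suffices to prove that $H^0({\N}(-1))=0$ and $h^0({\N})\leq7-u$.

In the plane, the homogeneous ideal of the nodes is generated by the $2\times2$ minors of $(\nabla P,\nabla Q)$.
So a form of degree $j$ vanishing at the nodes is $\Phi=\det(\nabla P,\nabla Q,A)$,
where $A=(A_0,A_1,A_2)$ consists of forms of degree $j-4$.
Put $A\cdot x=\sum A_ix_i$ and $\alpha=\sum A_idx_i$. In an affine chart, Euler's formula gives
\begin{equation}\label{eqn: Jacobian}
\Phi\,dx_1\wedge dx_2=(A\cdot x)\,dP\wedge dQ+3(PdQ-QdP)\wedge\alpha.
\end{equation}
Note that $P,Q$ are local coordinates at $b_i$.
Thus $\Phi(b_i)=0$ if and only if $A\cdot x$ vanishes at $b_i$.
When $A\cdot x=0$ identically, $\alpha$ is a section of $\Omega_{{\proj}^2}(j-3)$,
and $\Phi$ is singular at $b_i$ if and only if $\alpha(b_i)=0$.

Let $\Phi$ be a section of $I({\LL}_u+F)$.
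For $u=2,3$ it is a quartic through $b_6,\dots,b_9$. The linear form $A\cdot x$ vanishes at these points, so $A=0$.
For $u=1$ it is a quintic through $b_4,\dots,b_9$, singular at $b_8,b_9$.
These six points do not lie on a conic, so $A\cdot x=0$.
Then $\alpha\in H^0(\Omega_{{\proj}^2}(2))$ has two zeros, so $\alpha=0$.
This proves $H^0({\N}(-1))=0$. Since $\deg{\N}=-u$, it also finishes the case $u=1$.

Let $u=2,3$ and let $\Phi$ be a section of $I({\LL}_u+2F)$.
It is a septic through all base points, singular at $b_{u+3},\dots,b_8$, with multiplicity $\geq u$ at $b_9$.
The quartic $A\cdot x$ lies in the ideal $(P,Q)$.
After subtracting multiples of $\nabla P$ and $\nabla Q$ from $A$, we may assume $A\cdot x=0$.
Then $\alpha\in H^0(\Omega_{{\proj}^2}(4))$ vanishes at $b_{u+3},\dots,b_9$.
Let $\eta\ne0$ be a section of $\Omega_{{\proj}^2}(2)$ vanishing at $b_9$.
To first order at $b_9$ it is proportional to $PdQ-QdP$.
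By \eqref{eqn: Jacobian}, the cubic form $\alpha\wedge\eta$ has multiplicity $\geq u$ at $b_9$.
It also vanishes at the $6-u$ points $b_{u+3},\dots,b_8$.
Such cubics form a space of dimension $3$ for $u=2$, and $1$ for $u=3$.
If $\alpha\wedge\eta=0$, then $\alpha$ is $\eta$ times a conic through these $6-u$ points,
and such conics form a space of dimension $u$.
Hence $h^0({\N})\leq5$ for $u=2$, and $h^0({\N})\leq4$ for $u=3$.
\end{proof}

\section{Proof of Theorem \ref{thm: uniruled}}\label{sec: proof 2}

In this section we construct the families required in Proposition \ref{prop: criterion}.
For each genus we take the sequence $(u_1,\dots,u_n)$ in the following table.
\begin{equation*}
\begin{array}{c|l||c|l}
g & (u_j) & g & (u_j) \\ \hline
14 & (3,2,2,3) & 19 & (3,2,2,1,1) \\
15 & (3,2,2,2) & 20 & (3,2,1,1,1) \\
16 & (3,2,2,1) & 21 & (3,1,1,1,1) \\
17 & (3,2,1,1) & 25 & (2,1,1,1,1,1)
\end{array}
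\end{equation*}
In every case $g=8+4n-\sum u_j$ and $\sum(u_j+2)\leq19$.
We fix a general elliptic curve $F$ and a line bundle $L$ of degree $7$ on it.

\subsection{The teeth}

By a \textit{tooth} of type $u$ we mean a point $(H,b_1,\dots,b_9)$ of ${\rm Pic}^3(F)\times F^9$ with $\sum b_i\sim3H$,
such that the resulting pencil of cubics has the properties used in \S \ref{ssec: rational} and ${\LL}_u|_F\simeq L$.
The two linear equivalences can be solved for $b_1$ and $b_7$,
so the teeth of type $u$ form a dense open set $\mathcal{T}_u$ of ${\rm Pic}^3(F)\times F^7$.
The map $(b_1,\dots,b_{u+2})\colon\mathcal{T}_u\to F^{u+2}$ is smooth, with irreducible fibers.

We trivialize $\omega_F$.
The fiber of $T$ at $F$ is then $V=H^0(L)^{\vee}$.
By Lemma \ref{lem: tooth}, a tooth determines a subspace $U\subset V$ of dimension $u$,
namely the fiber of ${\Oh}(1)^{\oplus u}$.

\begin{lemma}\label{lem: span}
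For general teeth of types $u_1,\dots,u_n$ we have $U_1+\cdots+U_n=V$.
\end{lemma}

\begin{proof}
The condition is open, so one example suffices.
The group $F[7]$ acts on $\mathcal{T}_u$ by translation.
This moves $U$ by the corresponding element of the Heisenberg group of $L$, which acts irreducibly on $V$.
So we can translate the teeth one after another so that each enlarges the span, until the span is $V$.
This suffices for $n=5,6$, where $u_1+n-1=7$.

For $n=4$ it is enough to arrange also that $U_1\cap U_2=0$.
Let $p_1,p_2$ be the orthogonal projections to $U_1,U_2$ for an invariant Hermitian metric.
By Schur's lemma, the average of ${\rm tr}(p_1\gamma p_2\gamma^{-1})$ over $\gamma\in F[7]$ is $u_1u_2/7=6/7$.
Since this trace is at least $\dim(U_1\cap\gamma U_2)$, we have $U_1\cap\gamma U_2=0$ for some $\gamma$.
\end{proof}

\subsection{The handle}

Let $\mathcal{P}$ be the space of the following data:
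a curve $C_0\in|L\boxtimes{\Oh}(2)|$ on $F\times{\proj}^1$,
distinct points $t_1,\dots,t_n\in{\proj}^1$ over which the fibers $D_j$ of $C_0$ consist of seven distinct points,
and ordered subsets $Z_j\subset D_j$ of $u_j+2$ points.
It is etale over $|L\boxtimes{\Oh}(2)|\times({\proj}^1)^n$.
A general $C_0$ is smooth, connected, and simply branched at $28$ points, so its monodromy group is ${\Sym}_7$.
Hence $\mathcal{P}$ is irreducible.

\begin{lemma}\label{lem: independent}
For a general point of $\mathcal{P}$, the set $\bigcup_jZ_j\times\{t_j\}$
imposes independent conditions on $H^0(L\boxtimes{\Oh}(2))$.
\end{lemma}

\begin{proof}
Again one example suffices.
Write $L=R+p_1+\cdots+p_5$ with $\deg R=2$ and $p_i$ distinct.
Let $C_0$ be the union of the five sections $\{p_i\}\times{\proj}^1$,
the graph of the map $F\to{\proj}^1$ given by $|R|$, and one fiber. Take general $t_j$.
We let each of $Z_1,\dots,Z_4$ contain one point of the graph.
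The remaining points, at most $15$ in number, are distributed cyclically among the five sections.
After adding points, we may assume that each section carries exactly three.
They cut the $21$-dimensional space $H^0(L\boxtimes{\Oh}(2))$ down to
the $6$-dimensional space $H^0(R\boxtimes{\Oh}(2))$.
The latter restricts on the graph to the space of all cubic forms on ${\proj}^1$,
on which the last four points are independent.
\end{proof}

\subsection{Completion of the proof}

We choose a general point of $\mathcal{P}$,
and for each $j$ a general tooth of type $u_j$ with $(b_1,\dots,b_{u_j+2})=Z_j$.
Let $S_j\to B_j\simeq{\proj}^1$ be its elliptic surface.
By Lemma \ref{lem: independent}, $C_0$ follows any small deformation of the $Z_j$.
So $(Z_1,\dots,Z_n)$ is general, and Lemma \ref{lem: span} applies to our teeth.

The divisor $D_j$ is the restriction to $F$ of a unique $C_j\in|{\LL}_{u_j}|$.
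For each single $j$, the divisor $D_j$ is general in $|L|$,
so $D_j-Z_j$ is a general member of $|L-Z_j|$ relative to the tooth.
Hence $C_j$ is smooth and avoids the nodes of the fibers.
We glue $S_j$ to $F\times B_0$, where $B_0={\proj}^1$, along the fiber over $t_j$.
This gives a map from the comb $B=B_0\cup B_1\cup\dots\cup B_n$ to $\mathcal{G}$.

The bundle $W$ has no $H^1$ on any component of $B$. Therefore $H^1(B,W)$ is the cokernel of
\begin{equation*}
H^0(L\boxtimes{\Oh}(2))\to\bigoplus_jH^0(L)/H^0(L-Z_j),
\end{equation*}
which vanishes by Lemma \ref{lem: independent}.
The line bundle $\lambda$ has degree $0$ on $B_0$ and degree $1$ on the other components.
By \eqref{eqn: tangent} we get $H^1(B,T_{\mathcal{G}}|_B)=0$.
So our family extends over a smoothing of $B$ over ${\C}[[\varepsilon]]$ with regular total space,
first formally and then algebraically.

Identifying an algebraic closure of ${\C}((\varepsilon))$ with ${\C}$,
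we obtain a family $(S,C)$ over ${\proj}^1$ with smooth general fiber and $\deg\lambda=n$.
The curve $C_0\cup\dots\cup C_n$ is connected, is etale over the nodes of $B$, and is smooth elsewhere.
So $C$ is smooth and connected.
Its ramification divisor has degree $28+\sum(8-2u_j)$, so its genus is $8+4n-\sum u_j=g$.

It remains to show that $H^1({\proj}^1,T)=0$.
On the total space of the smoothing we consider $T'=T(B_1+\cdots+B_n)$, which agrees with $T$ on the generic fiber.
We have
\begin{equation*}
T'|_{B_0}\simeq V\otimes{\Oh}(n-2), \qquad
T'|_{B_j}\simeq{\Oh}^{\oplus u_j}\oplus{\Oh}(-1)^{\oplus7-u_j}\quad(j\geq1).
\end{equation*}
Hence $H^1(B,T')$ is the cokernel of the evaluation map
\begin{equation*}
V\otimes H^0({\Oh}(n-2))\to\bigoplus_jV/U_j.
\end{equation*}
The values of a section of ${\Oh}(n-2)$ at $t_1,\dots,t_n$ satisfy exactly one linear relation,
and all its coefficients are nonzero.
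So this cokernel is $V/(U_1+\cdots+U_n)$, which is zero by Lemma \ref{lem: span}.
By semicontinuity $H^1({\proj}^1,T)=0$.
Since $g\geq6n-11$ in all our cases, Proposition \ref{prop: criterion} gives Theorem \ref{thm: uniruled}.
\qed

\end{document}
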